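# Stable trivectors, rank three bundles in genus two, and K3 surfaces of genus 19

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benedetti, Bolognesi, Faenzi and Manivel showed that a general complex trivector in nine variables defines a degeneracy locus in $G(3,9)$ isomorphic to $\mathrm{SU}_C(3,\mathcal O(c))$, for a genus two curve $C$ and an undetermined point $c$. We prove that such a description holds exactly for the stable trivectors, in every characteristic, and that $c$ is the Weierstrass point attached to the trivector. We then prove the conjecture of Kanemitsu and Mukai on the K3 surfaces in these eightfolds. In particular, the moduli space of polarized K3 surfaces of genus 19 is unirational.

## 1. Introduction

Let $V$ be a nine-dimensional vector space over an algebraically closed field $\mathbf k$. Let $\mathcal U$ and $\mathcal Q$ be the tautological subbundle and quotient bundle on $G(3,V)$. A trivector $v\in\wedge^3V$ defines a section of $\wedge^3\mathcal Q$. We write $D(v)\subset G(3,V)$ for the scheme-theoretic preimage of the cone of decomposable trivectors. This is the locus $D_{Z_{10}}(v)$ of [BBFM].

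### Previous results

The main theorem of [BBFM] says that, for $\mathbf k=\mathbb C$ and $v$ **general**, $D(v)\cong \mathrm{SU}_C(3,\mathcal O(c))$ for **some** point $c$ of a genus two curve $C$. The isomorphism is the Hecke map $\phi_c$ recalled in §2.

Rains and Sam [RS1, RS2], extending [GSW, GS], attach to every $\mathrm{SL}(V)$-stable trivector a smooth genus two curve with a Weierstrass point $(C,P)$. They do so in every characteristic, and show that all such pairs occur.

Kanemitsu and Mukai [KM, §1.2] conjectured that the general K3 surface of genus 19 is a zero locus in this eightfold, with three further refinements. In [BBFM], a special family of these zero loci is shown by computer to consist of K3 surfaces of degree 36.

The moduli space $\mathcal F_g$ of primitively polarized K3 surfaces of genus $g$ is known to be unirational for $g\le 14$ and $g=16,18,20,22$, by work of Mukai, Farkas–Verra and others. Meng [Me] recently added $g=21$. To my knowledge, the case $g=19$ and the conjecture were open.

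### New results

**Theorem A.** *Let $\mathbf k$ have arbitrary characteristic, and let $v\in\wedge^3V$.*

1. *$D(v)$ is smooth of dimension 8 if and only if $v$ is stable.*
2. *If $v$ is stable, with associated pair $(C,P)$, then $\phi_P:\mathrm{SU}_C(3,\mathcal O(P))\to G(3,V)$ is an isomorphism onto $D(v)$. Every smooth genus two curve occurs.*
3. *Over $\mathbb C$, a Hecke map $\phi_c$ is an isomorphism onto some $D(v)$ if and only if $c$ is a Weierstrass point.*

For a line bundle $\xi$ of degree one on $C$, put $M=\mathrm{SU}_C(3,\xi)$. Let $\mathcal E$ be the universal bundle on $C\times M$, normalized so that $H=\det\mathcal E_x$ is the ample generator of $\operatorname{Pic}M$.

**Theorem B** (the Kanemitsu–Mukai conjecture). *Over $\mathbb C$, take general $(C,p,q)$ and general sections $s\in H^0(\mathcal E_p)$, $t\in H^0(\mathcal E_q)$. Put $S=\{s=t=0\}\subset M$ and $h=H|_S$.*

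1. *$(S,h)$ is a general primitively polarized K3 surface of genus 19. The space $\mathcal F_{19}$ is unirational.*
2. *For every $x\in C$, the bundle $\mathcal E_x|_S$ is stable, with Mukai vector $(3,h,6)$.*
3. *The resulting map from $C$ to the quartic surface $T=M_S(3,h,6)$ is the normalization of a one-nodal hyperplane section $C'$.*
4. *The map $(C,\{(p,[s]),(q,[t])\})\mapsto(S,h,C')$ is birational onto the family of dual surfaces $T^\vee$ over $\mathcal F_{19}$.*

In (4) the data are taken up to isomorphism of curves and tensoring by line bundles of degree zero. In particular we divide by $\operatorname{Jac}(C)[3]$, under which the map is invariant.

The proofs below use no computer calculation and do not rely on the results of [BBFM]. Theorem A rests on the Rains–Sam description of $v$ by the Cartan 3-form. Theorem B rests on a vanishing theorem, which we prove by combining Hecke correspondences [NR] with Teleman's local cohomology method [Te]; see [LM] for other applications of that method to universal bundles. The passage from vanishing to dominance follows Mukai's strategy. Meng [Me] uses a similar outline on a quiver moduli space, including the treatment of borderline weights and the proof of primitivity after maximal variation.

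## 2. Preliminaries

Write $J=\operatorname{Pic}^0C$ and $J^1=\operatorname{Pic}^1C$. Let $\Theta\subset J^1$ be the theta divisor, and put $V_C=H^0(J^1,3\Theta)$. Let $\rho:C\times M\to C$ be the projection. *Acyclic* means that all cohomology vanishes, including $H^0$.

### 2.1. Hecke maps

Let $\mathcal B_r(\xi)$ be the stack of rank $r$ bundles with an isomorphism $\det\cong\xi$. Let $E$ be its universal bundle, so that each $\det E_x$ is trivial. Put $\mathcal L=\det R\Gamma(C,E)^{-1}$.

For $r=3$ and $\deg\xi=1$, the stable locus is a $\mu_3$-gerbe over the smooth projective eightfold $M$, and
$$\mathcal E=E\otimes\mathcal L,\qquad H=\mathcal L^3 .$$
In characteristic zero, $\operatorname{Pic}M=\mathbb ZH$ and $K_M=-2H$ [DN].

In every characteristic, a semistable bundle $F$ of rank 3 and degree 0 satisfies $H^0(F\otimes L)=0$ for general $L\in J^1$ [Ra, Cor. 1.7.4]. The resulting theta map $\theta:\mathrm{SU}_C(3)\to\mathbb P(V_C)$ is a finite double cover, with $\theta_*\mathcal O=\mathcal O\oplus\mathcal O(-3)$; see [RS2, §3].

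Let $\mathbb P(\mathcal E)\to C\times M$ be the bundle of rank one quotients. A point of it determines a semistable bundle $F=\ker(E\to\mathbf k_x)$ of degree zero. Let $\mathcal P$ be a Poincaré bundle on $C\times J^1$, normalized at a point of $C$. On $\mathbb P(\mathcal E)\times J^1$ we have the canonical determinantal section of
$$\det R\Gamma(F\otimes\mathcal P)^{-1}=\mathcal O(1)\otimes\mathcal P\otimes\det R\Gamma(\mathcal E\otimes\mathcal P)^{-1}.$$
Since $\chi(E\otimes L)=1$, the last factor restricts to $\mathcal L\otimes\mathcal L^{-1}=\mathcal O$ on each $M\times\{L\}$. So it comes from a line bundle $\Xi$ on $J^1$, numerically equivalent to $3\Theta$. The section therefore gives a map
$$\rho^*\mathcal V^\vee\to\mathcal E,\qquad \mathcal V=\mathrm{pr}_{C*}(\mathcal P\otimes\Xi),$$
which is surjective by Raynaud's theorem.

When $\xi=\mathcal O(c)$ we have $\mathcal V_c=V_C$. This defines the **Hecke map**
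$$\phi_c:M\to G(3,V_C),\qquad \phi_c^*\mathcal U^\vee=\mathcal E_c .$$
It sends $E$ to the plane $\{\theta(F):F=\ker(E\to\mathbf k_c)\}$. The construction works equally over a discrete valuation ring.

**Lemma 2.1.** *In characteristic zero, each $\mathcal E_x$ is globally generated and has no higher cohomology. The bundle $\rho_*\mathcal E$ has rank 9 and degree $-3$.*

*Proof.* Global generation was just shown. Kodaira vanishing on $\mathbb P(\mathcal E_x)$ kills the higher cohomology.

To compute $H^0(\mathcal E_x)$, twist so that $\xi=\mathcal O(x)$. The map $\mathbb P(\mathcal E_x)\to \mathrm{SU}_C(3)$ is surjective. Its fibre over a stable $F$ is connected, being the image of the plane of upper modifications of $F$ at $x$. Hence $H^0(\mathcal E_x)=H^0(\theta^*\mathcal O(1))=V_C^\vee$, and $\rho_*\mathcal E\cong\mathcal V^\vee$. Grothendieck–Riemann–Roch gives
$$\deg\mathcal V=\int_{J^1}(1-\Theta)e^{3\Theta}=9-6=3.\qquad\square$$

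### 2.2. Results of Rains and Sam

We view $v$ as an alternating form on $V^\vee$, and use the following facts.

**(F1)** [RS1, §2] The trivector $v$ is non-stable if and only if $v(W_3,W_3,-)=0$ for some three-dimensional subspace $W_3\subset V^\vee$.

**(F2)** [RS1, §§3–5] Let $v$ be stable. Then $X=\{x\in\mathbb P(V^\vee):\operatorname{rk}v(x,-,-)\le4\}$ is an abelian surface, embedded by the complete linear system of three times a principal polarization. For $x\in X$, the curve $C_x=X\cap\mathbb P(\ker v(x,-,-))$ is a smooth theta divisor, and $x$ is a Weierstrass point of it. The pair associated with $v$ is $(C,P)=(C_x,x)$. Every pair arises.

There are finitely many symmetric theta divisors, so $C_x-x$ is independent of $x$. We may therefore identify $X=J^1$ and $V=V_C$ in such a way that
$$v\big(L,\,L(x-P),\,-\big)=0\qquad\text{for all }L\in J^1,\ x\in C. \tag{$*$}$$
This is the identification meant in Theorem A(2).

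**(F3)** [RS2, §4] For every $(C,P)$ there is a stable $\gamma\in\wedge^3V_C$ with the following property. Let $F$ be a stable bundle at which $\theta$ is étale. Use $d\theta$ to identify the hyperplane $\theta(F)^\perp\subset V_C^\vee$ with $H^0(\mathfrak{pgl}(F)\otimes K_C)$. Then the restriction of $\gamma$ to this hyperplane is a nonzero multiple of
$$(\varphi_1,\varphi_2,\varphi_3)\mapsto\operatorname{tr}([\varphi_1,\varphi_2]\varphi_3)(P).$$

We need (F3) only in characteristic zero.

## 3. The Hecke planes at $P$ lie in $D(v)$

The next lemma and the first assertion of Proposition 3.2 compare the two Rains–Sam constructions. We include proofs because we need the comparison in this precise form.

**Lemma 3.1.** *In every characteristic, the solutions $v\in\wedge^3V_C$ of $(*)$ form a space of dimension at most one.*

*Proof.* View $v$ as a section of $\mathcal O(3\Theta)^{\boxtimes3}$ on $(J^1)^3$. By $(*)$, it vanishes on the three distinct prime divisors $\{L_jL_i^{-1}\in C-P\}$, $i<j$. Identify $J^1$ with $J$. In the Néron–Severi group,
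$$3\sum_i \mathrm{pr}_i^*\Theta-\sum_{i<j}(\mathrm{pr}_j-\mathrm{pr}_i)^*\Theta=m^*\Theta,\qquad m=\mathrm{pr}_1+\mathrm{pr}_2+\mathrm{pr}_3 .$$
In the coordinates $(\mathrm{pr}_1,\mathrm{pr}_2,m)$, the residual line bundle is thus the external product of an element of $\operatorname{Pic}^0(J^2)$ and a principal polarization. It has $h^0\le1$. $\square$

**Proposition 3.2.** *In characteristic zero, $\gamma$ satisfies $(*)$, and $\phi_P(M)\subset D(\gamma)$.*

*Proof.* Call a stable bundle $F$ *good* if $\theta$ is étale at $F$.

Fix $x\ne P$ and put $L'=L(x-P)$. Every member of $|3\Theta|$ meets all its translates. So, as $L$ varies, the spaces $\mathbb P^6$ of divisors through $L$ and $L'$ cover $|3\Theta|$. For general $L$, a general point of this $\mathbb P^6$ is therefore $\theta(F)$ with $F$ good.

The determinantal divisor $\{F':H^0(F'\otimes L)\neq0\}$ is the pullback of a hyperplane, so it is smooth at $F$. Hence $h^0(F\otimes L)=1$, and the covector $L\in\theta(F)^\perp$ is the class of $s\otimes t$, where
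$$s\in H^0(F\otimes L),\qquad t\in H^0(F^\vee\otimes K_C\otimes L^{-1})$$
are generators. Likewise $L'$ is the class of $s'\otimes t'$. Now
$$[s\otimes t,\ s'\otimes t']=t(s')\,s\otimes t'-t'(s)\,s'\otimes t .$$
Here $t(s')\in H^0(\mathcal O(P+x))$ and $t'(s)\in H^0(\mathcal O(P+\iota x))$, where $\iota$ is the hyperelliptic involution. Both sections vanish at $P$.

By (F3), the vector $\gamma(L,L',-)\in V_C$ lies on the line $\theta(F)$. As this line moves in a $\mathbb P^6$, the vector is zero. By continuity, $(*)$ holds.

For the second assertion it suffices to treat a general $E\in M$. Such an $E$ contains a good $F$ with $E/F=\mathbf k_P$. Let $z$ be a local coordinate at $P$. Choose a local basis of $E$ such that $F=\langle e_1,e_2,ze_3\rangle$. The first-order deformations of $F$ in the Hecke plane are
$$\langle e_1+\epsilon ae_3,\ e_2+\epsilon be_3,\ ze_3\rangle .$$
Their classes in $H^1(\mathfrak{sl}(F))$ are those of the principal parts $z^{-1}u$, where $u$ runs over the nilradical of the stabilizer $\mathfrak p$ of the line $\langle ze_3\rangle\subset F_P$.

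Put $U=\phi_P(E)$. By Serre duality,
$$U^\perp=\{\varphi\in H^0(\mathfrak{pgl}(F)\otimes K_C):\varphi(P)\in\mathfrak p\}.$$
On $\mathfrak p$, the form $\operatorname{tr}([A_1,A_2]A_3)$ factors through the three-dimensional quotient $\mathfrak{pgl}_2$. So $\gamma|_{U^\perp}$ is decomposable, which means that $U\in D(\gamma)$. $\square$

Consequently, in characteristic zero every stable $v$ is proportional to the corresponding $\gamma$, and $D(v)\neq\emptyset$.

## 4. Proof of Theorem A(1) and (2)

Fix $U\in G(3,V)$ and put $W=U^\perp$. Let $Z\subset\wedge^3W^\vee$ be the decomposable cone. It has codimension 10 and is smooth away from $0$. Consider
$$\alpha:\mathrm{GL}(V^\vee)\to\wedge^3W^\vee,\qquad g\mapsto (g^*v)|_W .$$
The pullback of $D(v)$ under the smooth surjection $g\mapsto (gW)^\perp$ is $\alpha^{-1}(Z)$. Testing on rank one endomorphisms shows that $w\in\wedge^3W$ annihilates the image of $d\alpha_1$ if and only if
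$$v(a\lrcorner w,-)=0\qquad\text{for all }a\in V. \tag{4.1}$$

In every characteristic, a nonzero $w\in\wedge^3W$ has one of the following normal forms [CH]:
$$e_{123},\qquad e_{123}+e_{456},\qquad e_{124}+e_{235}+e_{316},\qquad e_{123}+e_{145}.$$

**Proposition 4.1.** *If $v$ is stable, then $\alpha$ is smooth and misses $0$, so $D(v)$ is smooth of dimension 8 at each of its points. If $v$ is not stable, then some tangent space of $D(v)$ has dimension at least 9.*

*Proof.* Let $v$ be stable. By homogeneity it suffices to work at $g=1$, for every $W$.

If $v|_W=0$, the weights $(1^6,(-2)^3)$ contradict the Hilbert–Mumford criterion. Suppose next that some $w\ne0$ satisfies (4.1). For the first three normal forms, the contractions of $w$ include $e_{12},e_{13},e_{23}$, which contradicts (F1).

For the last normal form, (4.1) says that
$$v(e_1,e_i,-)=0\quad(i\le5),\qquad v(e_2,e_3,-)+v(e_4,e_5,-)=0 .$$
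The second equation forces $v$ to vanish on $\wedge^3\langle e_2,\dots,e_5\rangle$. So $v$ vanishes on every basis triple of positive weight for the weights $(4,1^4,(-2)^4)$. This again contradicts stability.

Now let $v$ be non-stable, and take $W_3$ as in (F1). A basis of $W_3$ gives three alternating forms $v(e,-,-)$ on the six-dimensional space $V^\vee/W_3$. They have a common isotropic 3-space $W/W_3$, because the relevant top Chern class on $G(3,6)$ is $\sigma_{2,1}^3=2$.

Then $W_3$ lies in the radical of $v|_W$, so $v|_W\in Z$. If $v|_W=0$, the tangent space of $D(v)$ at $W^\perp$ has dimension 18. Otherwise the image of $d\alpha_1$ contains the tangent space $\mathfrak{gl}(W)\cdot v|_W$ of $Z$, and is annihilated by $\wedge^3W_3$. So the tangent space of $D(v)$ has codimension at most 9. $\square$

**Lemma 4.2.** *In characteristic zero, for stable $v$, the variety $D(v)$ is connected and $K_{D(v)}=\mathcal O(-2)$.*

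*Proof.* We compute the canonical bundle by adjunction, as in [BBFM]. On $D(v)$, the trivector trivializes $\det\mathcal Q'$ for a rank three subbundle $\mathcal Q'\subset\mathcal Q$. Put $\mathcal Q''=\mathcal Q/\mathcal Q'$. The normal bundle has graded pieces $\mathcal Q'\otimes\wedge^2\mathcal Q''$ and $\wedge^3\mathcal Q''$, so its determinant is $\mathcal O(7)$. Hence $K_{D(v)}=\mathcal O(-9+7)$.

For connectedness, consider
$$\mathcal D=\{(U,v):U\in D(v)\}\xrightarrow{\ \varpi\ }\wedge^3V .$$
The variety $\mathcal D$ is a locally trivial fibration over $G(3,V)$ with fibre $Z\times\mathbb A^{64}$, so it is normal and irreducible. The map $\varpi$ is proper and surjective.

We claim that $\varpi$ is smooth outside codimension two in $\mathcal D$. The locus $v|_W=0$ has codimension 10. So fix $W$ and a nonzero decomposable form $\beta=v|_W$. For a basis $f_1,f_2,f_3$ of a complement of $W$, the forms $\beta_j=v(f_j,-,-)|_W$ are free parameters. At a point where $\varpi$ is not smooth, (4.1) holds for some $w\ne0$. There are two cases.

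- Suppose $w$ has one of the first three normal forms. Then $v(W_3,W_3,-)=0$ for some $W_3\subset W$. Such a $W_3$ meets the radical of $\beta$ in dimension at least two, so it varies in a family of dimension 5. Each choice imposes 9 linear conditions on the $\beta_j$.
- Suppose $w$ has the last normal form. Then $[w]$ lies in the section $\beta(w)=0$ of an irreducible, linearly nondegenerate orbit of dimension 14. So it varies in dimension at most 13. Each choice imposes 15 linear conditions on the $\beta_j$.

This proves the claim.

Let $\mathcal D\to Y\to\wedge^3V$ be the Stein factorization; $Y$ is normal. A ramification divisor in $Y$ would give a divisor in $\mathcal D$ along which $\varpi$ is not smooth. By purity of the branch locus, $Y\to\wedge^3V$ is étale. It is therefore an isomorphism, and all fibres of $\varpi$ are connected. $\square$

**Proof of A(2) in characteristic zero.** By §3, $\phi_P$ maps $M$ to $D(v)$. It is finite, because $\phi_P^*\mathcal O(1)=H$. Both varieties are smooth connected eightfolds, and $\phi_P^*K_{D(v)}=K_M$. So the ramification divisor is empty. The degree of this étale cover divides $\chi(\mathcal O_M)=1$. $\square$

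**Proof of A(2) in positive characteristic.** Lift $(C,P)$ to the Witt ring $R$ of $\mathbf k$. To do so, lift an equation $y^2+a(x)y=f(x)$ with $\deg a\le2$, $\deg f=5$ and $P$ at infinity. The relative moduli space $M_R$ is smooth and projective over $R$, with connected fibres. We have the Hecke map $\phi:M_R\to G(3,V_R)$, where $V_R=H^0(J^1_R,3\Theta)$.

By §3, the solutions of $(*)$ over the fraction field form a line, spanned by a stable trivector. Choose a primitive generator $v_R\in\wedge^3V_R$. Its reduction is a nonzero solution of $(*)$, so it is proportional to $v$ by Lemma 3.1.

Proposition 4.1 applies to both fibres. Hence the map $\alpha$ over $R$ is smooth and misses $0$, and $D(v_R)$ is smooth over $R$. By the characteristic zero case, $\phi$ is a proper birational morphism $M_R\to D(v_R)$ of regular integral schemes, and is an isomorphism on generic fibres.

The exceptional locus lies in the irreducible special fibre of $M_R$. It is not that whole fibre, because $\phi$ is an isomorphism over the codimension one points of $D(v_R)$. By van der Waerden's purity theorem (EGA IV, 21.12.12), it is empty. $\square$

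Part (1) follows from (2) and Proposition 4.1. Part (3) is proved after Proposition 5.4.

## 5. A vanishing theorem

From now on $\mathbf k=\mathbb C$. A bundle on $\mathcal B_r(\xi)$ has **type $(n;a,b)$** if it is of the form
$$\mathcal F=\mathcal L^{-n}\otimes E_{x_1}\otimes\dots\otimes E_{x_a}\otimes E_{y_1}^\vee\otimes\dots\otimes E_{y_b}^\vee .$$
The points may coincide.

### 5.1. Cohomology on the stack

For $z\in C$, let $\mathcal H_z$ be the stack of inclusions $F\subset E$ whose quotient is a line $\Lambda$ supported at $z$. Remembering $E$ or $F$ gives two $\mathbb P^{r-1}$-bundles
$$\pi:\mathcal H_z\to\mathcal B_r(\xi),\qquad \pi':\mathcal H_z\to\mathcal B_r(\xi(-z)).$$
The line bundle $\Lambda$ is the tautological quotient for $\pi$ and the tautological subbundle for $\pi'$. Also $\pi'^*\mathcal L=\pi^*\mathcal L\otimes\Lambda$.

**Lemma 5.1.** *Let $r\ge2$, let $\xi$ have any degree, and let $\mathcal F$ have type $(n;a,b)$ on $\mathcal B_r(\xi)$. If $n>0$, then $H^0(\mathcal F)=0$. If $0<n\le r$, then $\mathcal F$ is acyclic.*

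*Proof.* Choose $z$ distinct from all $x_i$ and $y_j$. Then $\pi^*\mathcal F=\pi'^*\mathcal F'\otimes\Lambda^n$, where $\mathcal F'$ is given by the same formula on $\mathcal B_r(\xi(-z))$. The bundle $\Lambda^n$ is $\mathcal O(-n)$ on the fibres of $\pi'$. This proves everything except acyclicity for $n=r$.

In that case $\Lambda^r\cong\omega_{\pi'}$, so $H^i(\mathcal F)=H^{i-r+1}(\mathcal F')$. Iterating, we reach a negative cohomological degree. $\square$

### 5.2. Unstable strata

Let $\Sigma$ be a Harder–Narasimhan stratum with two steps, $0\to E_1\to E\to E_2\to0$. It is smooth, and its normal bundle is $\nu=H^1(C,E_1^\vee\otimes E_2)$. Put
$$\delta=\deg(E_1\otimes E_2^\vee)>0,\qquad c=\operatorname{rk}\nu=\delta+\operatorname{rk}E_1\operatorname{rk}E_2 .$$
Let $\Sigma_0$ be the stack of the graded objects $E_1\oplus E_2$. Its automorphism groups contain a central $\mathbb G_m$, which we let act with positive weight on $E_1$ and negative weight on $E_2$.

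The next lemma is Teleman's argument [Te], with the borderline weight retained as in [Me].

**Lemma 5.2.** *Suppose all weights of $(\mathcal F\otimes\det\nu)|_{\Sigma_0}$ are $\le0$, and let $\mathcal W$ be its weight zero part. Then $H^i_\Sigma(\mathcal F)=H^{i-c}(\Sigma_0,\mathcal W)$.*

*Proof.* The only nonzero local cohomology sheaf is $\mathcal H^c_\Sigma(\mathcal F)$. It has an exhaustive increasing filtration with quotients $\mathcal F\otimes\det\nu\otimes\operatorname{Sym}^j\nu$, $j\geq0$.

Locally over $\Sigma_0$, the stack $\Sigma$ is $[K^1/K^0]$, where $K^0\to K^1$ represents $R\operatorname{Hom}(E_2,E_1)$ and has positive weight. So the derived pushforward to $\Sigma_0$ is computed by a Chevalley–Eilenberg complex with graded pieces
$$(\mathcal F\otimes\det\nu)|_{\Sigma_0}\otimes\operatorname{Sym}^j\nu\otimes\operatorname{Sym}^l(K^1)^\vee\otimes\wedge^m(K^0)^\vee .$$
Only weight zero contributes to cohomology on $\Sigma_0$. Since $\nu$ and the $(K^i)^\vee$ have negative weights, only $\mathcal W$ remains. $\square$

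Now let $\deg\xi=1$. In the table, $G$ denotes a semistable bundle of rank two, and $L,L'$ denote line bundles. In each row, Riemann–Roch shows that $\mathcal L^{-1}$ has weight $\delta$. The weight of $\det\nu$ is $-3(\delta+2)$ in rank three and $-2(\delta+1)$ in rank two.

| stratum | $(E_1,E_2)$ | weights | $\delta$ | top weight of $\mathcal F\otimes\det\nu$ |
|---|---|---|---|---|
| I | $(G,L)$ | $(1,-2)$ | $1,4,7,\dots$ | $a+2b-6-(3-n)\delta$ |
| II | $(L,G)$ | $(2,-1)$ | $2,5,8,\dots$ | $2a+b-6-(3-n)\delta$ |
| rank two | $(L,L')$ | $(1,-1)$ | $1,3,5,\dots$ | $a+b-2-(2-n)\delta$ |

The remaining strata in rank three have three steps, of degrees $d_1>d_2>d_3$ with sum 1. Their codimension is $2(d_1-d_3)+3\ge9$.

**Lemma 5.3.** *Let $\mathcal F$ have type $(n;a,b)$ with $0\le n\le3$, and suppose that it descends to $M$. Then $H^8(M,\mathcal F)=0$. If $H^*_\Sigma(\mathcal F)=0$ for the finitely many strata I and II of codimension at most 8, then $H^i(M,\mathcal F)=H^i(\mathcal B_3(\xi),\mathcal F)$ for $i\le7$.*

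*Proof.* The group $H^8(M,\mathcal F)$ is dual to $H^0(M,\mathcal F^\vee\otimes\mathcal L^{-6})$. The latter vanishes by Lemma 5.1, because the unstable locus has codimension 3.

For the second assertion, add the unstable strata one at a time and use the local cohomology sequences. Only finitely many strata have codimension below any given bound. Those of codimension at least 9 do not affect $H^{\le7}$. $\square$

### 5.3. Cohomology on $M$

Results like the following go back to [NR]. We give a proof covering our case.

**Proposition 5.4.**

1. *$R\rho_*(\mathcal E\otimes\mathcal E_p^\vee)\cong\mathcal O_p[-1]$. Thus $\mathcal E_x\otimes\mathcal E_p^\vee$ is acyclic for $x\ne p$, while $\mathcal End\,\mathcal E_p$ has $h^0=h^1=1$ and no other cohomology.*
2. *The Kodaira–Spencer maps $T_pC\to H^1(\mathcal End\,\mathcal E_p)$ and $H^1(T_C)\to H^1(T_M)$ are isomorphisms.*

*Proof.* For the types $(0;0,0)$ and $(0;1,1)$, all top weights are negative. So Lemma 5.3 applies to them.

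Use $\mathcal H_p$ with $F\in\mathcal B_3(\xi)$ and $E\in\mathcal B_3(\xi(p))$. Both stacks have the same $H^*(\mathcal O)$ as $\mathcal H_p$. In degrees $\le 7$ this is $\mathbb C$, concentrated in degree zero.

We have $R\pi'_*\Lambda^{-1}\cong F_p^\vee$ and $R\pi_*\Lambda^{-1}=0$. On $C\times\mathcal H_p$ there is an exact sequence
$$0\to F\otimes\Lambda^{-1}\to E\otimes\Lambda^{-1}\to\mathcal O_{\{p\}\times\mathcal H_p}\to0 .$$
Hence, for every finite subscheme $\tau\subset C$ and every $i\le7$,
$$H^i(\tau\times\mathcal B_3(\xi),F\otimes F_p^\vee)=H^{i-1}(\mathcal O_\tau\otimes^{\mathbf L}\mathcal O_p).$$
Taking $\tau$ to be a point gives the fibrewise statements in (1).

Taking $\tau=2p$ gives $h^0=1$, and the same holds on $\tau\times M$ because the unstable locus has codimension 3. So the identity of $\mathcal E_p$ does not extend to first order. This means that the first Kodaira–Spencer map is nonzero, and that the torsion sheaf $R^1\rho_*(\mathcal E\otimes\mathcal E_p^\vee)$ has length one.

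It follows that $R\rho_*\operatorname{ad}\mathcal E=T_C[-1]$. We also have
$$R\,\mathrm{pr}_{M*}\operatorname{ad}\mathcal E=T_M[-1]. \tag{5.1}$$
So contraction with the Atiyah class identifies both $H^1(T_C)$ and $H^1(T_M)$ with $H^2(C\times M,\operatorname{ad}\mathcal E)$. A first-order deformation of $C$ and the induced deformation of $M$ have opposite images there, because $\mathcal E$ extends to their product. This proves the last assertion. $\square$

**Proof of Theorem A(3).** If $c$ is a Weierstrass point, apply A(2). Conversely, suppose that $\phi_c$ is an isomorphism onto $D(v)$. By A(1), $v$ is stable; let $(C_1,P)$ be its pair. By A(2), the moduli spaces of $C$ and $C_1$ are isomorphic, by a map identifying $\mathcal E_c$ with $\mathcal E_P$.

By Proposition 5.4, both $C$ and $C_1$ embed as open subspaces of the moduli space of simple bundles on $M$, with $c$ and $P$ going to the same point. Hence $(C,c)\cong(C_1,P)$. $\square$

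**Theorem 5.5.** *Let $C$ be any smooth genus two curve, let $p,q\in C$ be general, and put $N=\mathcal E_p\oplus\mathcal E_q$. For **every** $x\in C$, the following bundles on $M$ are acyclic:*

- *(a) $\mathcal End(\mathcal E_x)\otimes\wedge^iN^\vee$, for $1\le i\le5$;*
- *(b) $\mathcal E_x\otimes\wedge^iN^\vee$, for $2\le i\le6$.*

*Proof.* Expand the exterior powers, using $\wedge^2E_y^\vee\cong E_y$ and $\wedge^3E_y^\vee\cong\mathcal O$. Since $K_M=\det N^\vee$, Serre duality reduces us to the following types.

| $n$ | $(a,b)$ |
|---|---|
| 1 | $(0,1),\ (2,0),\ (1,2)$ |
| 2 | $(1,0),\ (0,2),\ (2,1),\ (1,3)$ |
| 3 | $(1,1),\ (3,0),\ (2,2)$ |

By Lemmas 5.1 and 5.3, it suffices to show that the local cohomology vanishes along the strata I and II of codimension at most 8. All top weights are $\le0$. They equal zero only in the following cases.

- (i) Type $(2;1,3)$, on stratum I with $\delta=1$.
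- (ii) The bundle $\mathcal L^{-3}\otimes E_x\otimes E_x^\vee\otimes E_p\otimes E_q^\vee$, and the same with $p,q$ exchanged, on strata I and II.
- (iii) The bundle $\mathcal L^{-3}\otimes E_x\otimes E_p\otimes E_q$, on strata II.

By Lemma 5.2, we must show that $\mathcal W$ is acyclic in these cases.

The stack $\Sigma_0$ is the stack of semistable rank two bundles $G$ of a given degree. Let $\mathcal Y$ be the corresponding stack with fixed determinant. A normalized Poincaré bundle $\mathcal P$ on $C\times J$ defines
$$J\times\mathcal Y\to\Sigma_0,\qquad (A,G)\mapsto (G\otimes A)\oplus(L_0\otimes A^{-2}),$$
where $L_0=\xi\otimes\det G^{-1}$ is fixed. After removing scalar automorphisms on both sides, this map is a $J[2]$-torsor. Since $\mathcal W$ has weight zero, it suffices to show that its pullback is acyclic.

*Case (i).* On each $\{A\}\times\mathcal Y$, both $\mathcal L$ and $\det\nu$ restrict to the determinant bundle $\mathcal L_2$ of the rank two stack. So $\mathcal W$ restricts to $\mathcal L_2^{-1}\otimes G_x$, which has type $(1;1,0)$.

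This bundle is acyclic on the whole rank two stack by Lemma 5.1. Its top weight on every unstable stratum is $-1-\delta<0$. So it is acyclic on $\mathcal Y$, and we conclude by pushing forward to $J$.

*Cases (ii) and (iii).* Restrict instead to $J\times\{G\}$. For a fixed bundle $B$ on $C$, the line bundle $\det R\Gamma(B\otimes\mathcal P^m)^{-1}$ on $J$ depends only on $m$ and on the rank and determinant of $B$. Its numerical class is $m^2\operatorname{rk}(B)\,\Theta$. Therefore
$$\mathcal L\equiv(2+4)\Theta,\qquad \det\nu\equiv18\,\Theta .$$
So $\mathcal L^{-3}\otimes\det\nu$ restricts to an element $\lambda_\Sigma\in\operatorname{Pic}^0(J)$, independent of $G,x,p,q$.

On stratum I, the top weight parts of $E_y$ and $E_y^\vee$ are sums of copies of $\mathcal P_y$ and $\mathcal P_y^2$ respectively. On stratum II they are sums of copies of $\mathcal P_y^{-2}$ and $\mathcal P_y^{-1}$. Hence $\mathcal W|_{J\times\{G\}}$ is a sum of copies of $\lambda_\Sigma\otimes\mathcal P_{\mathfrak d}^{\pm1}$. Here $\mathcal P_{\sum m_iy_i}=\bigotimes\mathcal P_{y_i}^{m_i}$, and $\mathfrak d$ is one of
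$$3x+p+2q,\qquad 3x+2p+q,\qquad 2x+2p+2q .$$

A nontrivial element of $\operatorname{Pic}^0(J)$ is acyclic, and $\mathfrak d\mapsto\mathcal P_{\mathfrak d}$ is an isomorphism $\operatorname{Pic}^6(C)\to\operatorname{Pic}^0(J)$. So we only need $\mathfrak d$ to avoid a fixed finite subset of $\operatorname{Pic}^6(C)$, for all $x$.

This requires each of the classes $p+2q$, $2p+q$ and $2p+2q$ to avoid finitely many curves in its Picard variety. Each of these three maps from $C^2$ is dominant. So the condition holds for general $(p,q)$. $\square$

## 6. Proof of Theorem B

**The parameter space.** Consider the tuples $(f,x_1,y_1,x_2,y_2)$, where $f$ is a squarefree sextic polynomial, $x_1\neq x_2$ and $y_i^2=f(x_i)$. They form a smooth rational variety, which dominates the moduli space of two-pointed genus two curves $(C,p,q)$.

Take $\xi=\mathcal O(p)$. Then $M$ and $\mathcal E=E\otimes\mathcal L$ exist in the family. By Lemma 2.1, the spaces $H^0(N)$ form a vector bundle of rank 18. Its total space $\mathcal X$ is rational.

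Take a general point of $\mathcal X$, with section $\sigma=(s,t)$. Theorem 5.5 applies to it. Since $N$ is globally generated, $\sigma$ is transverse to the zero section.

**Step 1: the invariants of $S$.** Suppose $\mathcal F\otimes\wedge^iN^\vee$ is acyclic for $1\le i\le5$. The Koszul resolution of $I_S$ and Serre duality then give
$$H^j(\mathcal F\otimes I_S)\cong H^{j+5}(\mathcal F\otimes K_M)\cong H^{3-j}(\mathcal F^\vee)^\vee. \tag{6.1}$$
By Theorem 5.5(a), this applies to $\mathcal End\,\mathcal E_x$ and to its summand $\mathcal O$. Since that theorem holds for all $x$, (5.1) shows that it also applies to $T_M$.

For $\mathcal F=\mathcal O$ we get $h^0(\mathcal O_S)=1$ and $h^1(\mathcal O_S)=0$. By adjunction $K_S$ is trivial, so $S$ is a K3 surface.

For $\mathcal F=\mathcal End\,\mathcal E_x$, Proposition 5.4 gives $h^j(\mathcal F\otimes I_S)=0,0,1,1$ for $j=0,1,2,3$. Hence $\mathcal E_x|_S$ is simple, its $\operatorname{Ext}^1$ has dimension 2, and
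$$T_xC\to\operatorname{Ext}^1(\mathcal E_x|_S,\mathcal E_x|_S)\quad\text{is injective for all }x. \tag{6.2}$$

For $\mathcal F=T_M$ we get
$$h^2(T_M\otimes I_S)=h^1(\Omega^1_M)=1. \tag{6.3}$$

Finally, Theorem 5.5(b) and Proposition 5.4 give
$$R\rho_*(\mathcal E\otimes I_S)\cong R\rho_*(\mathcal E\otimes N^\vee)\cong(\mathcal O_p\oplus\mathcal O_q)[-1]. \tag{6.4}$$
So $\chi(\mathcal E_x|_S)=9$, and the Mukai vector of $\mathcal E_x|_S$ is $(3,h,6)$. This vector is isotropic, because the bundle is simple with two-dimensional $\operatorname{Ext}^1$. Hence $h^2=36$.

**Step 2: the family has 19 moduli.** Let $\mathcal A$ be the Atiyah algebra of $N$. Let $\mathcal K$ be the kernel of the map $\mathcal A\to N$, $\partial\mapsto\partial\sigma$, which is surjective by transversality. The group $H^1(\mathcal K)$ classifies the first-order deformations of $(M,N,\sigma)$. There are exact sequences
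$$H^0(N)\to H^1(\mathcal K)\to H^1(\mathcal A),\qquad H^1(\mathcal End\,N)\to H^1(\mathcal A)\to H^1(T_M).$$
By Proposition 5.4, moving $C$ accounts for all of $H^1(T_M)$, and moving $p$ and $q$ accounts for all of $H^1(\mathcal End\,N)$. (The accompanying change of $\xi$ is absorbed by twisting with a cube root.) Moving $\sigma$ accounts for $H^0(N)$. So the tangent space of $\mathcal X$ surjects onto $H^1(\mathcal K)$.

Let $T_M\langle S\rangle$ be the sheaf of vector fields tangent to $S$. The symbol map $\mathcal K\to T_M\langle S\rangle$ is surjective, with kernel
$$\ker(N\otimes N^\vee\to N\otimes I_S).$$
This kernel is resolved by the bundles $N\otimes\wedge^iN^\vee$, $2\le i\le6$, so it is acyclic by Theorem 5.5(b). Thus $H^1(\mathcal K)=H^1(T_M\langle S\rangle)$.

Now use (6.3) and the exact sequence
$$0\to T_M\otimes I_S\to T_M\langle S\rangle\to T_S\to0 .$$
They show that the Kodaira–Spencer map of our family has corank at most one in the 20-dimensional space $H^1(T_S)$. Its image is therefore the whole 19-dimensional space of deformations preserving $h$. By the local Torelli theorem, a very general member has Picard rank one. Fix such a member.

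**Step 3: $h$ is primitive.** Suppose not. Since $h^2=36$ and the intersection form is even, $h=3h'$. The bundle $F=\mathcal E_p|_S(-h')$ and its dual are then simple, with Mukai vector $(3,0,0)$.

As $\chi(F)=3$, one of the two has a nonzero section; say $F$ does. Since $\chi(\mathcal O_S)=2>\chi(F)/3$, the bundle $F$ is not Gieseker semistable. Its maximal destabilizing subsheaf gives
$$0\to A\to F\to B\to0,\qquad\operatorname{Hom}(A,B)=0,$$
with $A$ and $B$ of positive rank. For such a sequence, Mukai's inequality [Mu, §2] says that
$$\operatorname{ext}^1(A,A)+\operatorname{ext}^1(B,B)\le\operatorname{ext}^1(F,F)=2 .$$
Let $\mathbf v_A,\mathbf v_B$ be the Mukai vectors. We have $\operatorname{ext}^1(A,A)\ge\mathbf v_A^2+2$, and likewise for $B$. So $\mathbf v_A^2$ and $\mathbf v_B^2$ are both nonpositive, and are not both zero.

On the other hand, write $\mathbf v_A=(r,\ell,m)$ and $\mathbf v_B=(3-r,-\ell,-m)$. In Picard rank one,
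$$\frac{\mathbf v_A^2}{r}+\frac{\mathbf v_B^2}{3-r}=\Big(\frac1r+\frac1{3-r}\Big)\ell^2\ge0 .$$
This is a contradiction, so $\operatorname{Pic}S=\mathbb Zh$.

Primitivity is constant in a connected smooth family. We therefore obtain a rational map $\mathcal X\dashrightarrow\mathcal F_{19}$, which is dominant by Step 2. This proves (1).

Assertions (2) and (3) are constructible conditions, so it suffices to prove them for our very general member.

**Step 4: stability.** Since $\operatorname{Pic}S=\mathbb Zh$, a slope-destabilizing torsion-free quotient of $\mathcal E_x|_S$ has degree $\le0$. It is globally generated, hence trivial, and so it splits off. This contradicts simplicity and proves (2).

**Step 5: the nodal curve.** The argument parallels the genus 13 case in [KM]. Put $\mathbf v=(3,h,6)$. By Mukai's theorem [Mu], $T$ is a K3 surface and $H^2(T,\mathbb Z)\cong\mathbf v^\perp/\mathbf v$. On algebraic classes, this Hodge isometry is given up to sign by determinant line bundles [HL, §§6.1, 8.1].

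The algebraic part of $\mathbf v^\perp/\mathbf v$ is generated by $(1,0,-2)$. This class has square 4, and is the Mukai vector of $[\mathcal O_S]-3[\mathcal O_{\rm pt}]$. Hence $\operatorname{Pic}T=\mathbb Z\hat h$, where $\hat h$ embeds $T$ as a quartic surface.

Let $g:C\to T$ be the classifying map. By Lemma 2.1 and (6.4),
$$\pm\deg g^*\hat h=\deg R\rho_*(\mathcal E|_{C\times S})-3\deg\xi=(-3+2)-3=-4 .$$
So $g_*[C]=\hat h$, and $g$ is birational onto an integral hyperplane section $C'$. This curve has arithmetic genus 3 and geometric genus 2. It therefore has exactly one singular point, which is a node or a cusp. By (6.2), $g$ is unramified, so the point is a node. This proves (3).

**Step 6: birationality.** The source and target in (4) are irreducible, of dimensions $5+8+8$ and $19+2$. So it suffices to prove that the map is injective on a dense open set.

Suppose two general data give the same $(S,h,C')$. By (3), both curves are the normalization $C$ of $C'$. We then have two bundles on $C\times S$ whose restrictions to each $\{x\}\times S$ are simple and isomorphic. They differ by a line bundle from $C$, which has degree zero by comparing determinants. After twisting by it, the two embeddings $S\subset M$ coincide.

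By (6.4), $H^0(\mathcal E_x\otimes I_S)$ is zero for $x\notin\{p,q\}$, and is one-dimensional for $x=p,q$. In those two cases it is spanned by $s$ and $t$ respectively. Thus $S\subset M$ determines $\{(p,[s]),(q,[t])\}$, and the two data agree. This proves (4). $\square$
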